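\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bA{\mathbb A}
\def\bP{\mathbb P}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cN{\mathcal N}
\def\ls{\lesssim}
\def\e{\epsilon}
\DeclareMathOperator{\rot}{rot}

\title[Stability outside a no-slip disk]{Stability of non-symmetric stationary Navier-Stokes flows with arbitrary circulation outside a no-slip disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Navier-Stokes equations outside a disk under the no-slip condition.
We prove that the flow $\mu x^\perp/|x|^2$ driven by the rotation of the disk is asymptotically stable under small $L^2$ perturbations for every $\mu\neq0$, which was known only for small $|\mu|$.
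The same holds for nearby stationary flows with no symmetry, such as those of Hillairet and Wittwer.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Navier-Stokes equations in $\Omega:=\{x\in\R^2;\ |x|>1\}$,
\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \nabla\cdot u=0, & t>0,\ x\in\Omega,\\
u=u^*, & t>0,\ x\in\partial\Omega .
\end{array}
\right.
\end{equation}
The unknowns are the velocity $u$ and the pressure $p$, and $u^*$ is the prescribed velocity on the wall. If the disk rotates rigidly, so that $u^*=\mu x^\perp$ with $x^\perp:=(-x_2,x_1)$, then \eqref{NS} has the stationary solution
\[
U_\mu(x):=\mu\frac{x^\perp}{|x|^2}.
\]
Its circulation is $2\pi\mu$, and its Reynolds number is $|\mu|$.

In three dimensions, the stability of small exterior flows goes back to Heywood \cite{He} and Borchers-Miyakawa \cite{BM}. Their arguments use Hardy's inequality, which fails in a planar exterior domain. A substitute is available under symmetry assumptions, see Yamazaki \cite{Ya}, and for small multiples of $x/|x|^2$, see Guillod \cite{Gu}. It is shown in \cite{Gu} that there is no such substitute for $U_\mu$. Hence the energy method does not apply to $U_\mu$, however small $\mu\ne0$ is.

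Maekawa \cite{Ma1} overcame this difficulty by computing the resolvent, and proved that $U_\mu$ is stable under small $L^2$ perturbations if $|\mu|$ is sufficiently small. Higaki \cite{Hi1} extended the result to nearly circular obstacles, and a small flux was added by Maekawa \cite{Ma2} and Higaki \cite{Hi2}. All of these works need a small Reynolds number.

At large Reynolds numbers, Li-Zhang-Zhang \cite{LZZ} studied circular flows in $\Omega$ under a slip condition of Navier type. When the vorticity is prescribed on the wall, the enstrophy of a perturbation decreases, and unstable eigenvalues are excluded at once. A no-slip wall, in contrast, creates vorticity, and one faces an eigenvalue problem of Orr-Sommerfeld type. For the plane Couette flow this problem was treated by Wasow \cite{Wa}, and was settled for all Reynolds numbers by Romanov \cite{Ro} with the help of numerical computation. For $U_\mu$, to our knowledge, even spectral stability has been open unless $|\mu|$ is small. In particular, the available theorems do not reach the non-symmetric stationary flows of Hillairet-Wittwer \cite{HW}, which are constructed for $|\mu|>\sqrt{48}$.

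This paper removes the smallness of $\mu$ for the no-slip problem. We show that $U_\mu$ is linearly and nonlinearly stable for every $\mu\neq0$, together with all stationary flows close to it in a weighted norm.

Our resolvent estimate shares an idea with the method which Maekawa-Tsurumi \cite{MT} used to construct stationary flows in $\R^2$. In the $n$-th angular Fourier mode, the transport of vorticity by $U_\mu$ replaces the exponent $|n|$ of the Laplacian by $\zeta_n=(n^2+in\mu)^{1/2}$, as observed in \cite{HW}. As in \cite{MT}, we decide mode by mode whether the transport is a principal term or a perturbation, and use the strict inequality $\Re\zeta_n>|n|$ to remove a logarithmic loss. The resolvent problem reduces stability to the absence of zeros of an integral of the Bessel function $K_{\zeta_n}$, which already appears in \cite{Ma1}. The main new step is to exclude these zeros for all $n$ and $\mu$.

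Section 2 contains the notation and the statements. Section 3 begins with a plan of the proof, and then treats the zeros, the resolvent and the nonlinear problem in this order.

\section{Main result}

We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$. Let $L^2_\sigma$ be the closure in $L^2(\Omega)^2$ of the solenoidal test fields, and let $\bP$ be the orthogonal projection onto it. For a real solenoidal field $U\in W^{1,\infty}(\Omega)^2$ we set
\[
\bA_Uv:=\bP(-\Delta v+U\cdot\nabla v+v\cdot\nabla U),\qquad
D(\bA_U):=L^2_\sigma\cap H^1_0(\Omega)^2\cap H^2(\Omega)^2 .
\]
This is a lower order perturbation of the Stokes operator, so $-\bA_U$ generates an analytic semigroup. If $U$ is a stationary solution of \eqref{NS}, then the equation for $v=u-U$ is
\begin{equation}\label{INS}
v(t)=e^{-t\bA_U}v_0-\int_0^te^{-(t-s)\bA_U}\bP(v\cdot\nabla v)(s)\,ds .
\end{equation}

\begin{thm}\label{thm:1}
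For every $\mu\in\R\setminus\{0\}$ and $\alpha>0$ there is $\varepsilon>0$, locally uniform in $\mu$, with the following property. Let $U\in W^{1,\infty}(\Omega)^2$ be a stationary solution of \eqref{NS} such that
\begin{equation}\label{condition}
\sup_{x\in\Omega}|x|^{1+\alpha}|U(x)-U_\mu(x)|\le\varepsilon .
\end{equation}

$(1)$ For $1<q\le2$ there is $C=C(\mu,\alpha,q)$ such that for $f\in L^2\cap L^q$ and $t>0$,
\begin{equation}\label{LpLq}
\|e^{-t\bA_U}\bP f\|_2+t^{\frac12}\|\nabla e^{-t\bA_U}\bP f\|_2\le Ct^{\frac12-\frac1q}\|f\|_q .
\end{equation}

$(2)$ If $v_0\in L^2_\sigma$ and $\|v_0\|_2\le\varepsilon$, then \eqref{INS} has a unique solution $v\in C([0,\infty);L^2_\sigma)\cap C((0,\infty);H^1_0)$ with $\|v(t)\|_2+t^{1/2}\|\nabla v(t)\|_2\le C(\mu,\alpha)\|v_0\|_2$, and
\[
\lim_{t\to\infty}\big(\|v(t)\|_2+t^{\frac12}\|\nabla v(t)\|_2\big)=0 .
\]
\end{thm}

The choice $U=U_\mu$ gives the stability of the flow around a rotating disk at every Reynolds number. Next let $|\mu_0|>\sqrt{48}$. For smooth $u^*$ with zero flux near $\mu_0x^\perp$, a stationary solution $U$ is obtained in \cite{HW} by the inverse mapping theorem, in a space whose norm controls the left side of \eqref{condition} for some $\alpha>0$ and some $\mu$ near $\mu_0$. Hence these flows are stable when $u^*$ is close enough to $\mu_0x^\perp$. No symmetry is required of $U$ or $v_0$. We do not estimate the dependence of $\varepsilon$ on $\mu$, and we make no claim about large or three-dimensional perturbations.

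The spectral fact behind Theorem \ref{thm:1} is the following. We put $\Sigma:=\{z\neq0;\ |\arg z|\le\pi/4\}$.

\begin{thm}\label{thm:2}
Let $n\ge1$ be an integer, $\beta>0$ and $\zeta:=(n^2+i\beta)^{1/2}$. Then the function
\[
F(z):=\int_z^\infty t^{1-n}K_\zeta(t)\,dt
\]
has no zeros in $\Sigma$.
\end{thm}

The proof compares two pieces of information. At a zero on $\partial\Sigma$, the phase of the integrand has to turn by more than $\pi$, and this keeps the wall away from the critical layer. At such a distance an exact formula for $F$ can be evaluated with controlled errors, and its modulus and its phase cannot both fit a zero. The decimals below are rounded values of explicit expressions, and no equation is solved numerically.

\section{Proof}

\subsection{Outline}

By a reflection we may assume $\mu>0$. Since $\rot U_\mu=0$, we have
\[
\bA_{U_\mu}v=\bP(-\Delta v+U_\mu^\perp\rot v).
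\]
This operator preserves the $n$-mode, that is, the space of fields $e^{in\theta}(v_r(r)e_r+v_\theta(r)e_\theta)$ in polar coordinates. By complex conjugation it suffices to study $n\ge0$. For $n\geq1$ we write
\[
\beta:=n\mu,\qquad \zeta:=(n^2+i\beta)^{\frac12}=\xi+i\eta,\qquad A:=\frac{\zeta+n}2,\qquad B:=\frac{\zeta-n}2 .
\]
Thus $\xi>n$, $2\xi\eta=\beta$ and $AB=i\beta/4$. All powers and logarithms take principal values.

Let $v$ be an $n$-mode with $(\lambda+\bA_{U_\mu})v=\bP f$, and write $\rot v=\omega(r)e^{in\theta}$ and $\rot f=g(r)e^{in\theta}$. Then
\begin{equation}\label{vor}
\lambda\omega-\omega''-\frac1r\omega'+\frac{\zeta^2}{r^2}\omega=g .
\end{equation}
By the no-slip condition, $v$ has the stream function $\psi(r)e^{in\theta}$ with
\begin{equation}\label{psi}
\psi(r)=\frac1{2n}\int_1^r\Big\{\Big(\frac r\rho\Big)^n-\Big(\frac\rho r\Big)^n\Big\}\omega(\rho)\rho\,d\rho .
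\end{equation}
The field $\nabla^\perp(r^{-n}e^{-in\theta})$ is a gradient in $L^2$. Integrating it against $v$ we find, for rapidly decaying $\omega$, that
\begin{equation}\label{orth}
\int_1^\infty r^{1-n}\omega(r)\,dr=0 .
\end{equation}
If $g=0$ and $\lambda=z^2$ with $z\in\Sigma$, then $\omega$ is a multiple of $K_\zeta(zr)$. So an eigenvalue is a zero of $F$.

In Subsections 3.2--3.4 we exclude zeros on $\partial\Sigma$, and deduce Theorem \ref{thm:2} by continuity in $\beta$. Subsection 3.5 gives the resolvent estimate. The standard facts on $I_\zeta$, $K_\zeta$ and $\Gamma$ that we use are in \cite[Chapters 5 and 10]{DLMF}.

\subsection{Necessary conditions for a zero}

We start with the energy identity.

\begin{prop}\label{prop:1}
If $F(z)=0$ for some $z\in\Sigma$, then $\Im z^2<0$ and $\beta>(n^2-1)\sqrt{2n^2+2}$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:1}]
Let $\omega(r)=K_\zeta(zr)$ and define $\psi$ by \eqref{psi}. Since $F(z)=0$, the function $\psi$ is a multiple of $r^{-n}$ up to an exponentially small term. Hence $h(y):=e^{-y}\psi(e^y)$, extended by zero to $y<0$, belongs to $H^2(\R)$, and $r\omega=((\partial_y+1)^2-n^2)h$. We multiply \eqref{vor} by $r\overline\psi$ and integrate. With $P(t):=(1+it)^2-n^2$ and the unitary Fourier transform $\hat h$, this gives
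\[
z^2\int_1^\infty\Big(|\psi'|^2+\frac{n^2}{r^2}|\psi|^2\Big)r\,dr
+\int_\R\big\{|P|^2+2\beta t+i\beta(n^2-1+t^2)\big\}|\hat h|^2dt=0 .
\]
The imaginary part yields the first claim. The real part yields the second, because for $t\ne0$,
\[
|P|^2=(n^2-1)^2+(2n^2+2)t^2+t^4>2(n^2-1)\sqrt{2n^2+2}\,|t| .\qedhere
\]
\end{proof}

It remains to examine the ray $\arg z=-\pi/4$. For $s\in\R$ we set
\[
z:=\beta^{\frac12}e^{-\frac{i\pi}4-s},\qquad \delta:=e^{-2s},\qquad \tau:=1-\delta,\qquad V:=\beta\tau,\qquad \sigma:=(n^2+iV)^{\frac12}.
\]
Until the end of Subsection 3.4 a prime means $d/ds$. The function $V$ is increasing and concave, and vanishes at the critical layer $s=0$. In particular $V'\le V/s$ for $s>0$. The function $w(s):=K_\zeta(z)$ solves $w''=\sigma^2w$ and decays faster than any exponential as $s\to-\infty$. Therefore
\begin{equation}\label{green}
w'\overline w(s)=\int_{-\infty}^s\big(|w'|^2+(n^2+iV)|w|^2\big),
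\end{equation}
and $w$ does not vanish. We further put
\[
m=a+ib:=\frac{w'}w,\qquad \gamma:=n-2,\qquad W:=Vs^2,\qquad X:=\gamma_+s,
\]
where $\gamma_+:=\max\{\gamma,0\}$. Note that $F(z)$ is a nonzero constant multiple of
\[
\Phi(s):=\int_{-\infty}^se^{\gamma t}w(t)\,dt .
\]

\begin{prop}\label{prop:2}
Suppose that $\Phi(s_*)=0$. Then $s_*>0$, and the following hold at $s=s_*$.

$(1)$ $V(s\coth s-1)>2\pi$ and $W>\pi(6+X)$.

$(2)$ $a\ge n$ and $4ab\ge V$. Consequently $|m|^2\ge V/2$ and $|\sigma/m|\le1.44$.

$(3)$ If $n\ge3$, then $s|m-\gamma|\ge2$ and $W\ge8X^2$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:2}]
By \eqref{green} and $|w'|^2+n^2|w|^2\ge n(|w|^2)'$, we have $a\ge n$ on $\R$. Moreover $b|w|^2=\int_{-\infty}^sV|w|^2$, so there is $s_1>0$ with $b<0$ for $s<s_1$ and $b>0$ for $s>s_1$. Let $\phi$ be a continuous argument of $w$, so that $\phi'=b$.

{\it Step 1: The phase turns by more than $\pi$.}
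The function $E:=e^{-ns}\Im[(w'+nw)\overline\Phi]$ satisfies
\[
E'=e^{-2s}b|w|^2+\tfrac12Ve^{-(2n-2)s}(|\Phi|^2)' .
\]
On $(-\infty,0]$ the factor $Ve^{-(2n-2)s}$ is nonpositive and increasing, so integration by parts shows that $E<0$ there. In particular $s_*>0$. Since $(e^{ns}\Im[w\overline\Phi])'=e^{2ns}E$, we also have $\Im[w\overline\Phi](0)<0$.

The argument $\vartheta:=\phi+\arg(m+n)$ of $w'+nw$ satisfies $\vartheta'=V\Re[(m+n)^{-1}]$. Hence
\[
\vartheta(0)\le\vartheta(s_1)=\phi(s_1)\le\phi(0)<\vartheta(0)+\pi/2 .
\]
Thus $w(s_1)$ is a combination of $w(0)$ and $(w'+nw)(0)$ with nonnegative coefficients. It follows that $\Im[e^{-i\phi(s_1)}\Phi]$ is positive at $s=0$. Its derivative is $|\Phi'|\sin(\phi-\phi(s_1))$, which is nonnegative on $[0,s_1]$, and remains so as long as $\phi-\phi(s_1)\le\pi$. We conclude that
\begin{equation}\label{turn}
s_*>s_1,\qquad \phi(s_*)-\phi(s_1)>\pi .
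\end{equation}

{\it Step 2: Proof of $(1)$.}
For $s>s_1$, the bound $a\ge n$ gives $b(s)\le\int_0^se^{-2nt}V(s-t)\,dt$. From now on let $s=s_*$. By \eqref{turn},
\[
\pi<\int_0^se^{-2(n-1)t}h(t)\,dt,\qquad h(t):=e^{-2t}\int_0^{s-t}V .
\]
Here $0\le h\le Vs$ and $\int_0^sh=\frac V2(s\coth s-1)\le W/6$. The first inequality of (1) follows. Since the weight is nonincreasing and $(1-e^{-2x})/(2x)\le1/(1+x)$, we also get
\[
\pi<Vs\int_0^{s/6}e^{-2(n-1)t}dt\le\frac W{6+(n-1)s}.
\]

{\it Step 3: Proof of $(2)$.}
Choose $s_2\in(s_1,s)$ with $\phi(s_2)=\phi(s)-\pi$. Then $|w(s)-w(s_2)|\ge|w(s)|$, so \eqref{green} and the Schwarz inequality give $1/a\le s-s_2$. The function $|w|$ is convex, as $|w|''=(n^2+b^2)|w|$, and $V$ is concave. Hence for $0\le t\le1/a$,
\[
|w(s-t)|\ge(1-at)|w(s)|,\qquad V(s-t)\ge(1-at)V(s).
\]
Inserting this in $b|w|^2=\int_{s_1}^sV|w|^2$, we obtain $b\ge V/(4a)$. Finally $|m|^2\ge2ab$ and $|\sigma|^4\le a^4+16a^2b^2\le\frac{64}{15}|m|^4$.

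{\it Step 4: Proof of $(3)$.}
We have $((m-\gamma)\Phi')'=(n^2-\gamma^2+iV)\Phi'$. Since $\Phi(s)=0$, it follows that
\[
(m-\gamma)\Phi'(s)=i\int_0^\infty\big(V(s-t)-V(s)\big)\Phi'(s-t)\,dt .
\]
Using $|\Phi'(s-t)|\le e^{-(2\gamma+2)t}|\Phi'(s)|$, we find $|m-\gamma|\le V'/(4\gamma(\gamma+1))\le V/(4\gamma^2s)$. On the other hand, $|m-\gamma|(|m-\gamma|+2\gamma)\ge|m^2-\gamma^2|\ge2ab\ge V/2$. For $x:=s|m-\gamma|$ these inequalities read
\[
4X^2x\le W\le2x(x+2X).
\]
In particular $x\ge2X(X-1)$. If $x<2$, then (1) gives $\pi(6+X)<8+8X$, so $X>2$ and $x>4$, which is absurd. Hence $x\ge2$ and $W\ge8X^2$.
\end{proof}

\subsection{An identity at a zero}

We now combine Lommel's integral with a Liouville-Green approximation of $I_\zeta$. Both tools are classical, see \cite{DLMF,Ol}, but we need explicit errors.

\begin{prop}\label{prop:3}
Suppose that $\Phi(s)=0$, and put $c:=2/\tau-n$ and $\nu:=4(n-1)/\beta$. Then
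\begin{equation}\label{id}
\frac{\delta(m+c)(1+\e_1)}{\tau(1-i\nu)}
=(m+\sigma)\Big(\frac\zeta\sigma\Big)^{\frac12}\frac{\Gamma(1-A)\Gamma(1+B)}{\Gamma(1+\zeta)}\Big(\frac z2\Big)^{2A}
\exp\Big(\int_s^\infty(\sigma-\zeta)+\e_2\Big).
\end{equation}
Here $|\e_2|\le1.2\,d<0.05$ with $d:=V'/(4\sqrt2\,V^{3/2})$, and
\begin{equation}\label{e1}
|\e_1|\le0.245\quad(n\le2),\qquad |\e_1|\le\min\Big\{\frac{24+21X}{4\pi(6+X)},\frac58\Big\}\quad(n\ge3).
\end{equation}
For $n=1$ we also have $|\e_1|\le8\delta(2+3\delta)/(\beta\tau^3)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:3}]
{\it Step 1: A formula for $F$.}
Let $t_j:=\prod_{l=1}^j\frac{-z^2/4}{(A-l)(B+l)}$. The function $y:=-z^{-n}\sum_{j\ge1}t_j$ solves $y''-(\zeta^2+z^2)y=-z^{2-n}$. Hence $F(z)-(yw'-y'w)$ is constant, and we claim that
\begin{equation}\label{lommel}
F(z)=2^{-n}\Gamma(1-A)\Gamma(1+B)-z^{-n}K_\zeta(z)\sum_{j\ge1}(m-n+2j)t_j .
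\end{equation}
To see this, fix $\zeta$ and regard $n$ as a complex parameter. For $\Re n<2-\xi$ we may let $z\to0$, and the constant is $\int_0^\infty t^{1-n}K_\zeta\,dt=2^{-n}\Gamma(1-A)\Gamma(1+B)$. Both sides of \eqref{lommel} are meromorphic in $n$, with no real poles because $\eta>0$. This proves the claim.

{\it Step 2: The series.}
Since $(A-l)(B+l)=i\beta/4+l(n-l)$, we have
\[
t_j=\frac{\delta^jp_j}{1-i\nu},\qquad p_j:=\prod_{l=2}^j\Big(1+\frac{4l(n-l)}{i\beta}\Big)^{-1}.
\]
Each factor has modulus at most $1$, and $|n-l|\le l-1+\gamma_+$ for $l\geq2$. Therefore
\[
|p_j-1|\le\frac8\beta\binom{j+1}3+\frac{4\gamma_+}\beta\Big\{\binom{j+1}2-1\Big\}.
\]
We define $\e_1$ by requiring that the sum in \eqref{lommel} equal the left side of \eqref{id}. If every $p_j$ were $1$, we would have $\e_1=0$. With $D:=|m+c|$ we have $|m-n+2j|\le D+2(j-1)$. Summing the binomial series, we obtain
\begin{equation}\label{e1a}
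|\e_1|\le\frac{8\delta}{\beta\tau^3}\Big(1+\frac{2(1+3\delta)}{D\tau}\Big)+\frac{4\gamma_+}{\beta\tau^2}\Big(1-\tau^2+\frac{6\delta}{D\tau}\Big).
\end{equation}
Since $D\tau\ge2$, this proves the last assertion of the proposition. Next we use
\[
\frac{4\delta}{\tau^2}=\frac1{\sinh^2s},\qquad \frac{1+3\delta}\tau\le2\coth s,\qquad \frac{\cosh s}{\sinh^3s}\le\frac1{s^3},
\]
together with $2s(1-\tau^2)/\tau\le(1+\tau)(1-\tau/2)\le9/8$. Then \eqref{e1a} gives
\[
|\e_1|\le\frac1W\Big(2+\frac94X+\frac{8+6X}{sD}\Big).
\]
If $n\le2$, then $sD\ge s|m|\ge\sqrt{3\pi}$ and $W>6\pi$, whence $|\e_1|\le0.245$. If $n\ge3$, then $sD\ge s|m-\gamma|\ge2$, whence $|\e_1|\le(24+21X)/(4W)$. Now \eqref{e1} follows from Proposition \ref{prop:2}. For the bound $5/8$ we use $W>\pi(6+X)$ when $X\le7/4$, and $W\ge8X^2$ otherwise.

{\it Step 3: The factor $K_\zeta$.}
Let $\tilde w(s):=I_\zeta(z)$ and $\tilde m:=-\tilde w'/\tilde w$. The analogue of \eqref{green} on $[s,\infty)$ shows that $\tilde m$ lies in the open first quadrant for $s>0$. Hence $R:=(\tilde m-\sigma)/(\tilde m+\sigma)$ satisfies $|R|<1$, and
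\[
R'=2\sigma R-\frac{\sigma'}{2\sigma}(1-R^2),\qquad \Big|\frac{\sigma'}{2\sigma}\Big|\le\frac{V'}{4V},\qquad 2\Re\sigma\ge\sqrt{2V}.
\]
Integrating from $+\infty$, we get $|R|\le(1+\sup|R|^2)d$ on $[s,\infty)$. The function $d$ is decreasing, and $d(s)\le1/(4\sqrt{2W})<0.041$. So first $|R|<0.082$, and then $|R|\le1.007d$. It follows that $\int_s^\infty|\sigma'R/(2\sigma)|\le1.007d(s)/6$.

The logarithmic derivative of $(\tilde m+\sigma)\tilde w$ is $-\sigma+(1-R)\sigma'/(2\sigma)$. As $s\to\infty$, this function is asymptotic to $2\zeta(z/2)^\zeta/\Gamma(1+\zeta)$. Thus
\[
(\tilde m+\sigma)\tilde w=2(\zeta\sigma)^{\frac12}\frac{(z/2)^\zeta}{\Gamma(1+\zeta)}\exp\int_s^\infty\Big(\sigma-\zeta+\frac{\sigma'R}{2\sigma}\Big).
\]
On the other hand, the Wronskian relation gives
\[
\frac1{K_\zeta(z)}=(m+\tilde m)\tilde w=\frac{m+\sigma}{2\sigma}\Big(1+R\,\frac{\sigma-m}{\sigma+m}\Big)(\tilde m+\sigma)\tilde w .
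\]
Here $|\sigma-m|\le|\sigma+m|$, since $m$ and $\sigma$ lie in the first quadrant. We substitute the last two formulas in \eqref{lommel} with $F(z)=0$. This yields \eqref{id} with $|\e_2|\le1.007(1.022+1/6)d\le1.2d$.
\end{proof}

\subsection{Absence of zeros}

For $n=1$ and small $\beta$, the two terms in \eqref{lommel} can nearly cancel. We therefore treat this range first, keeping the Gamma functions exact.

\begin{prop}\label{prop:4}
If $n=1$ and $\xi\le17/8$, then $\Phi$ has no real zeros.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:4}]
Here $\beta<8$, $|\zeta+1|<3.65$ and $\zeta=1+2B$. Suppose that $\Phi(s)=0$. Proposition \ref{prop:2} (1) says that $s-1+(1+s)\delta>2\pi/\beta$. This forces $s>3/2$, so $(1+s)\delta<1/8$, and hence $\delta<e^{-7/4-4\pi/\beta}$. In particular
\begin{equation}\label{small}
\delta<0.037,\qquad \delta/\beta<0.0046,\qquad \delta/\beta^2<0.0006 .
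\end{equation}
By $\delta=-(z/2)^2/(AB)$ and the duplication formula, \eqref{id} becomes
\begin{equation}\label{id1}
\Big(\frac z4\Big)^{2B}=\frac{\Gamma(\frac12+B)}{\Gamma(\frac12)\Gamma(1-B)}\cdot\frac{1+2B}{1+B}\cdot\frac{m+1}{m+1+2B}\,e^{\e},
\end{equation}
where
\[
\e:=\log\frac1\tau+\log\frac{m+c}{m+1}+\log\frac{m+\zeta}{m+\sigma}+\frac12\log\frac\sigma\zeta+\int_s^\infty(\zeta-\sigma)+\log(1+\e_1)-\e_2 .
\]
The first two terms are each bounded by $\delta/\tau$. The next three are each bounded by $|B|\delta$, because $|\zeta-\sigma|\le\beta\delta/|\zeta+1|=2|B|\delta$. By Proposition \ref{prop:3} and \eqref{small}, the last two are bounded by $20\delta/\beta$ and $2\delta/\beta$. Therefore
\[
\Big|\frac\e{2B}\Big|\le1.5\delta+3.65\Big(2.1\frac\delta\beta+22\frac\delta{\beta^2}\Big)<0.15 .
\]
Let $\Psi:=\Gamma'/\Gamma$ be the digamma function. Taking logarithms in \eqref{id1} and dividing by $2B$, we find $k\in\Z$ such that
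\begin{equation}\label{log1}
\begin{split}
\log\frac z4={}&\int_0^1\Big\{\frac{\Psi(\frac12+tB)+\Psi(1-tB)}2+\frac1{2(1+B+tB)}-\frac1{m+1+2tB}\Big\}dt\\
&+\frac\e{2B}-\frac{2\pi k(\zeta+1)}\beta .
\end{split}
\end{equation}
Write $tB=x+iy$, so that $0\le x\le9/16$ and $y\ge0$.

The real part of the integrand is at least $\frac12\{\Psi(\frac12+x)+\Psi(1-x)-\frac1{1+x}\}$. This function is concave, and exceeds $-1.78$ at $x=0$ and at $x=9/16$. If $k\le0$, then \eqref{log1} gives $\log|z/4|>-1.93$. But $\log|z/4|=\frac12\log(\beta\delta/16)<-1.99$. Hence $k\ge1$.

We turn to the imaginary part. We have
\[
\Im\big[\Psi(\tfrac12+tB)+\Psi(1-tB)\big]=H(\tfrac12+x)-H(1-x),\qquad H(\rho):=\sum_{l\ge0}\frac y{(l+\rho)^2+y^2}.
\]
Since $H$ is nonincreasing, this is nonpositive for $x\ge1/4$, and it never exceeds $H(\frac12)-H(\frac32)\le1$. The imaginary parts of the other two terms of the integrand are at most $0$ and $1/4$. Thus
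\[
-\frac\pi4=\arg z\le\min\Big\{\frac12,\frac1{4(\xi-1)}\Big\}+\frac14+0.15-\frac\pi\xi .
\]
The right side is increasing on $(1,17/8]$ and is less than $-0.85$ at $\xi=17/8$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:5}
If $n\ge2$, or if $n=1$ and $\xi\ge17/8$, then $\Phi$ has no real zeros.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:5}]
Suppose that $\Phi(s)=0$. We first record that
\begin{equation}\label{sizes}
\beta\ge\tfrac{255}{32},\quad V\ge7\quad(n=1),\qquad\qquad \beta>1.18n^3,\quad V\ge2n^2\quad(n\ge2).
\end{equation}
The bounds on $\beta$ come from the hypothesis and from Proposition \ref{prop:1}. The bounds on $V$ follow from $W>6\pi$ if $s\le3/2$ and $s\le3/n$, respectively, and from $V=\beta\tau$ otherwise. In both cases $\eta>1.76$, $|\zeta|>2.8$, $|A|>1.4$ and $|B|>0.88$.

{\it Step 1: Stirling's formula.}
For $\Re x>0$ we have, by \cite[\S5.11(ii)]{DLMF},
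\[
\Gamma(x)=\sqrt{2\pi}\,x^{x-\frac12}\exp\Big(-x+\frac1{12x}+\mathsf r(x)\Big),\qquad|\mathsf r(x)|\le\frac1{90|x|^3}.
\]
Since $(z/2)^{2A}=(AB\delta)^Ae^{-i\pi A}$, the reflection formula gives
\begin{align*}
\frac{\Gamma(1-A)\Gamma(1+B)}{\Gamma(1+\zeta)}\Big(\frac z2\Big)^{2A}
&=\frac{-2\pi i}{1-e^{2\pi iB}}\cdot\frac{\Gamma(1+B)(AB\delta)^A}{\Gamma(A)\Gamma(1+\zeta)}\\
&=e^{-\frac{i\pi}4}\Big(\frac{\pi\beta}{2\zeta}\Big)^{\frac12}\Big(\frac B\zeta\Big)^\zeta\delta^Ae^{n+\zeta+\e_3}.
\end{align*}
Here, using $B^{-1}-A^{-1}=4n/(i\beta)$,
\[
|\e_3|\le\frac n{3\beta}+\frac1{12|\zeta|}+\frac{|A|^{-3}+|B|^{-3}+|\zeta|^{-3}}{90}-\log(1-e^{-\pi\eta})<0.13 .
\]
Differentiation shows that $\int_s^\infty(\sigma-\zeta)=\sigma-\zeta+\zeta\log\frac{2\zeta}{\zeta+\sigma}$. In particular $\int_0^\infty(\sigma-\zeta)=n-\zeta+\zeta\log(\zeta/A)$. Hence \eqref{id} says that, for some $k\in\Z$ and $|\e|<0.18$,
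\begin{equation}\label{log2}
\begin{split}
\Theta+\int_0^s(\sigma+\gamma)={}&\frac12\log\frac{\pi\beta\tau^2}{2\sigma}+\log\Big(1+\frac\sigma m\Big)+\log\frac m{m+c}\\
&+\log(1-i\nu)-\log(1+\e_1)+\e+\Big(2k-\frac14\Big)\pi i,
\end{split}
\end{equation}
where
\[
\Theta:=\zeta\log\frac AB-2n=\int_0^n\frac{2t^2\,dt}{n^2-t^2+i\beta},\qquad\Re\Theta\ge0,\qquad-\frac{2n^3}{3\beta}\le\Im\Theta\le0 .
\]

{\it Step 2: We have $k\ge1$.}
Since $\Im\sigma=V/(2\Re\sigma)$, where $V$ is concave and $\Re\sigma$ is increasing,
\[
\int_0^s\Im\sigma\ge\frac s2\Im\sigma(s)=\frac{\sqrt W}2\,\Im\Big[\Big(\frac{n^2}V+i\Big)^{\frac12}\Big].
\]
By \eqref{sizes}, the imaginary part of the left side of \eqref{log2} therefore exceeds $1.34$ if $n=1$, and $0.63$ if $n\ge2$.

Suppose that $k\le0$. If $n=1$, we use $\arg(m+\sigma)-\arg(m+c)\le\pi/2$. The imaginary part of the right side is then at most $\pi/2+0.25+0.18-\pi/4<1.22$, which is impossible.

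Let $n\ge2$, and put $y:=\sigma/m$ and $\chi:=\arg(1+y)$. We claim that $\chi\le\frac23\arg\sigma$. Otherwise $0<\arg y-\chi<\chi/2$, and the sine rule $\sin\chi=|y|\sin(\arg y-\chi)$ gives $|y|>2\cos(\pi/8)$, contrary to $|y|\le1.44$. Next, $\arg\frac m{m+c}$ is nonpositive if $c\le0$. If $c>0$, it is at most $c/|m|\le1/(s|m|)<0.33$, because $c\le2\delta/\tau\le1/s$. Since $0\le\arg\sigma\le\pi/4$, the imaginary part of the right side is at most
\[
\frac\pi{24}+0.33+\arcsin\frac58+0.18-\frac\pi4<0.54 .
\]
This is again impossible.

{\it Step 3: Comparison of modulus and phase.}
We apply to \eqref{log2} the real linear functional
\[
\ell(x):=\Re x-\tfrac35\Im x,\qquad|\ell(x)|\le\tfrac76|x| .
\]
Put $Y:=\beta^{1/2}\tau^{3/2}$. Using $\ell(\Theta)\ge0$, $|\sigma|\ge V^{1/2}$, $\arg\sigma\le\pi/4$ and $k\ge1$, we obtain
\begin{equation}\label{budget}
3.06<\frac{39\pi}{40}\le T_1+T_2+T_3+T_4+T_5+0.21 .
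\end{equation}
Here $T_1:=\frac12\log\frac{\pi Y}2-\int_0^s(\ell(\sigma)+\gamma)$, and $T_2,\dots,T_5$ are the values of $\ell$ at the second to fifth terms on the right side of \eqref{log2}.

For $T_1$ we use
\[
\ell(\sigma)\ge\frac25\Big(\frac V2\Big)^{\frac12},\qquad\int_0^s\tau^{\frac12}\ge\frac{\tau^{3/2}}3,\qquad
\max_{Y>0}\Big(\frac12\log\frac{\pi Y}2-\frac{\sqrt2}{15}Y\Big)<0.561 .
\]
For $n\ge2$ these give $T_1\le0.57-X$. For $n=1$, the hypothesis $\xi\ge17/8$ is equivalent to $\ell(\zeta)\ge1$. Moreover $\ell(\sigma)\ge\tau^{1/2}\ell(\zeta)$, since $\ell((x+i\beta)^{1/2})$ increases with $x>0$. Hence
\[
\int_0^s(\ell(\sigma)-1)\ge(\ell(\zeta)-1)\frac{\tau^{3/2}}3-\int_0^\infty(1-\tau^{\frac12})\ge\frac{\sqrt2}{15}Y-\frac13-(1-\log2),
\]
and $T_1\le1.21$.

For $T_2$, let $y=\sigma/m$ and $\chi=\arg(1+y)$ as before. Since $\Re y\ge0$ and $|y|\le1.44$, we have $|\chi|\le\arctan1.44$ and $T_2\le\log(1.44+\cos\chi)+\frac35|\chi|$. The last expression increases with $|\chi|$ on this range, so $T_2\le1.28$.

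If $c\ge0$, which is the case for $n\le2$, then $m/(m+c)$ has modulus at most $1$ and nonnegative argument. So $T_3\le0$. If $c<0$, then $|\log\frac m{m+c}|\le\gamma/|m-\gamma|\le X/2$ by Proposition \ref{prop:2} (3). In all cases $T_3\le\frac7{12}X$.

Next $T_4\le\frac12\nu^2+\frac35\nu$. By \eqref{sizes}, this is $0$ for $n=1$, at most $0.35$ for $n=2$, and at most $0.19$ for $n\ge3$.

Finally $T_5\le-\frac76\log(1-|\e_1|)$. By \eqref{e1}, $T_5\le0.33$ for $n\le2$. For $n\ge3$ we get $T_5\le0.65$ if $X\le1/2$, $T_5\le0.84$ if $X\le1$, and $T_5\le1.15$ for all $X$. Thus $T_5\le0.75+\frac5{12}X$.

Altogether, the right side of \eqref{budget} is at most $3.03$ for $n=1$, at most $2.74$ for $n=2$, and at most $3.00$ for $n\ge3$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We set
\[
\cF(z):=z^{\zeta+n-2}F(z)=\int_1^\infty r^{1-n}z^\zeta K_\zeta(zr)\,dr .
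\]
For $z\in\Sigma$ we have $|z^\zeta K_\zeta(zr)|\le Cr^{-\xi}$, locally uniformly in $\beta$. Since $\xi>n\ge1$, dominated convergence shows that $\cF$ is continuous in $(z,\beta)\in\overline\Sigma\times(0,\infty)$, with
\begin{equation}\label{F0}
\cF(0)=\frac{2^{\zeta-1}\Gamma(\zeta)}{\zeta+n-2}\neq0 .
\end{equation}
For large $|z|$ we have $F(z)=\sqrt{\pi/2}\,z^{1/2-n}e^{-z}(1+O(|z|^{-1}))$, uniformly for bounded $\beta$. By Propositions \ref{prop:1}, \ref{prop:4} and \ref{prop:5}, there are no zeros on $\partial\Sigma$. Hence the number of zeros in $\Sigma$ does not depend on $\beta>0$, and it suffices to consider small $\beta$.

For $n\ge2$ we conclude by Proposition \ref{prop:1}. For $n=1$ this case is contained in \cite{Ma1}, and we include a short argument. Suppose that there are zeros $z\in\Sigma$ along a sequence $\beta\to0$. They are bounded, and $F$ tends locally uniformly to $K_0$, which has no zeros in $\Sigma$. So $z\to0$. Uniformly for $\zeta$ near $1$ we have $t^\zeta K_\zeta(t)=2^{\zeta-1}\Gamma(\zeta)+O(|t|)$. Therefore
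\[
0=F(z)=2^{\zeta-1}\Gamma(\zeta)\frac{z^{-2B}-1}{2B}+c_0+o(1)
\]
with a real constant $c_0$. This means that $\log z=c_0+o(1)-2\pi k(\zeta+1)/\beta$ for some $k\in\Z$. Since $z\to0$, we have $k\ge1$. Then $\arg z\le-\pi/\xi+o(1)$, contrary to $z\in\Sigma$.
\end{proof}

\subsection{Resolvent estimate for $U_\mu$}

Let $\Pi:=\{\lambda\ne0;\ \Re\lambda\ge0\}$ and $[v]_\lambda:=|\lambda|^{1/2}\|v\|_2+\|\nabla v\|_2$. From now on, $\ls$ means inequality up to a constant which depends only on $\mu,\alpha,q$ and is locally uniform in $\mu\ne0$.

\begin{prop}\label{prop:6}
Let $\mu\ne0$, $\alpha>0$ and $1<q\le2$. Then $\Pi$ lies in the resolvent set of $-\bA_{U_\mu}$. For $\lambda\in\Pi$, the weak solution $v\in L^2_\sigma\cap H^1_0$ of $(\lambda+\bA_{U_\mu})v=\bP(f+\nabla\cdot G)$ satisfies
\begin{equation}\label{res}
[v]_\lambda\ls\cN:=|\lambda|^{\frac1q-1}\|f\|_q+\||x|^{\frac\alpha2}G\|_2 .
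\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:6}]
It suffices to prove \eqref{res} for $f,G\in C_c^\infty(\Omega)$ and for those $\lambda\in\Pi$ which lie in the resolvent set. Indeed, the case $q=2$ then bounds the resolvent by $C/|\lambda|$. So these $\lambda$ form a nonempty, open and closed subset of the connected set $\Pi$. For such $\lambda$ the weak problem is uniquely solvable for data in the dual of $L^2_\sigma\cap H^1_0$, and \eqref{res} extends by density.

{\it Step 1: The transport as a perturbation.}
The Gagliardo-Nirenberg inequality gives $\|v\|_{q/(q-1)}\ls|\lambda|^{1/q-1}[v]_\lambda$. Testing the equation with $v$, we obtain
\begin{equation}\label{energy}
\tfrac13[v]_\lambda^2\le\Big|\int_\Omega(\rot v)\,U_\mu^\perp\cdot\overline v\,dx\Big|+C\cN[v]_\lambda .
\end{equation}
The same inequality holds for the projection of $v$ onto any set of modes. The integral is at most $|\mu||\lambda|^{-1/2}[v]_\lambda^2$, which proves \eqref{res} for $|\lambda|\ge\Lambda$ with $\Lambda$ large. The integral vanishes on the $0$-mode. For an $n$-mode with $|n|\ge2$, the Cartesian components have angular frequencies $n\pm1$, so
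\begin{equation}\label{hardy}
\||x|^{-1}v\|_2\le(|n|-1)^{-1}\|\nabla v\|_2 .
\end{equation}
Hence \eqref{res} holds for the sum of the modes $n=0$ and $|n|\ge N$, with $N$ large.

{\it Step 2: The transport as a principal term.}
It remains to treat a single mode $1\le n<N$, with $\lambda=z^2$, $z\in\Sigma$ and $L:=(\Lambda/|\lambda|)^{1/2}\ge1$. We replace $f$ and $G$ by their $n$-modes, whose moduli depend only on $r$, and extend them by zero.

The Green function of \eqref{vor} on $(0,\infty)$, for the measure $\rho\,d\rho$, is $\cG(r,\rho)=I_\zeta(zr_<)K_\zeta(zr_>)$. Here $r_<:=\min\{r,\rho\}$ and $r_>:=\max\{r,\rho\}$. For $t\in\Sigma$ we have
\[
|I_\zeta(t)|\ls|t|^\xi(1+|t|)^{-\xi-\frac12}e^{\Re t},\qquad|K_\zeta(t)|\ls|t|^{-\xi}(1+|t|)^{\xi-\frac12}e^{-\Re t},
\]
and applying $t\,d/dt$ costs a factor $1+|t|$. Therefore
\[
(1+|z|\rho)|\cG|+\rho|\partial_\rho\cG|\ls\kappa(r,\rho):=(r_</r_>)^\xi e^{-|z||r-\rho|/2}.
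\]
Let $\omega_f$ and $\omega_G$ be the solutions given by $\cG$ for the sources $\rot f$ and $\rot\nabla\cdot G$. We integrate by parts once and twice, respectively, and use the equation for $\partial_\rho^2\cG$. This gives
\[
|\omega_f(r)|\ls\int_0^\infty\kappa|f|\,d\rho,\qquad|\omega_G(r)|\ls|G(r)|+\int_0^\infty\Big(|z|+\frac1\rho\Big)\kappa|G|\,d\rho .
\]

Because $\xi>1$, the last integral operator is bounded on $L^2(r\,dr)$ and on $L^1(dr)$, uniformly in $z$. Indeed, after conjugation by the weight, its two parts are dominated by convolutions with integrable kernels in $r$ and in $\log r$. Since $\int_1^\infty|G|\,dr\ls\||x|^{\alpha/2}G\|_2$, we get
\[
\|\omega_G\|_{L^2(rdr)}+\|\omega_G\|_{L^1(dr)}\ls\cN .
\]

Let $\varphi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We claim that
\begin{equation}\label{wf}
\|\omega_f\|_{L^2(rdr)}+\int_0^{2L}|\omega_f|\,dr+\Big|\int_0^\infty\varphi\Big(\frac rL\Big)\Big(\frac rL\Big)^{1-n}\omega_f\,dr\Big|\ls|\lambda|^{\frac1q-1}\|f\|_q .
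\end{equation}
This is a statement on $(0,\infty)$, and by scaling we may assume $L=1$. The kernel $\kappa/\rho$ is bounded by the symmetric kernel $r_>^{-1}e^{-|z||r-\rho|/2}$. The latter is bounded in $L^{p_0}(\rho\,d\rho)$, uniformly in $r$, for each $1\le p_0<2$. By Young's inequality for integral operators, $\|\omega_f\|_{L^p(rdr)}\ls\|f\|_q$ for $p=2$ and for some $p>2$. This bounds the first two terms of \eqref{wf}. For the third, we multiply \eqref{vor} by $\varphi r^{1-n}$ and move all derivatives onto this function. The result is bounded by $\|\omega_f\|_{L^2(rdr)}+\|f\|_q$, which proves the claim.

{\it Step 3: The boundary correction.}
Since $\omega\in L^2(r\,dr)$, we have $\omega=\omega_f+\omega_G+c_1z^\zeta K_\zeta(zr)$ for $r>1$. By \eqref{orth} and Step 2,
\[
|c_1\cF(z)|=\Big|\int_1^\infty r^{1-n}(\omega_f+\omega_G)\,dr\Big|\ls\cN .
\]
Theorem \ref{thm:2} and \eqref{F0} show that $|\cF(z)|$ is bounded below for $|z|^2\le\Lambda$. So $|c_1|\ls\cN$. As $|z^\zeta K_\zeta(zr)|\ls r^{-\xi}$ and $\xi>1$, we arrive at
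\[
\|\rot v\|_2+\int_1^L|\omega|\,dr\ls\cN .
\]
If $n\ge2$, the integral in \eqref{energy} is now $\ls\cN[v]_\lambda$ by \eqref{hardy}. If $n=1$, then \eqref{psi} gives $|v(r)|\le2\int_1^r|\omega|\,d\rho$. Splitting the integral at $r=L$, we bound it by a multiple of $\cN^2+\cN L^{-1}\|v\|_2$. In both cases \eqref{res} follows from \eqref{energy}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}\mbox{}

{\it Step 1: The linear estimate.}
Let $\lambda\in\Pi$, $v\in D(\bA_U)$ and $(\lambda+\bA_U)v=\bP f$. Then $v$ solves the equation of Proposition \ref{prop:6} with
\[
G=-(U-U_\mu)\otimes v-v\otimes(U-U_\mu).
\]
By \eqref{condition} and the weighted Hardy inequality in $\Omega$,
\[
\||x|^{\frac\alpha2}G\|_2\le2\varepsilon\||x|^{-1-\frac\alpha2}v\|_2\le\frac{4\varepsilon}\alpha\|\nabla v\|_2 .
\]
By linearity, the constant in front of this norm in \eqref{res} can be taken independent of $q$. For small $\varepsilon$ we thus obtain
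\begin{equation}\label{resU}
[v]_\lambda\ls|\lambda|^{\frac1q-1}\|f\|_q .
\end{equation}
As in the proof of Proposition \ref{prop:6}, the case $q=2$ shows that $\Pi$ lies in the resolvent set of $-\bA_U$. By a Neumann series and the resolvent identity, the resolvent exists and satisfies \eqref{resU} in a sector $|\arg\lambda|\le\theta_0$ with $\theta_0>\pi/2$. We represent $e^{-t\bA_U}$ by the Dunford integral over the rays $\arg\lambda=\pm\theta_0$, joined by an arc of radius $1/t$. Then \eqref{resU} gives \eqref{LpLq}. In particular $e^{-t\bA_U}\bP$ extends to $L^q$.

{\it Step 2: The nonlinear problem.}
We follow the method of Kato \cite{Ka}. Put $E_v(t):=\|v(t)\|_2+t^{1/2}\|\nabla v(t)\|_2$. Ladyzhenskaya's inequality gives
\[
\|(v\cdot\nabla\tilde v)(t)\|_{4/3}\ls t^{-\frac34}E_v(t)E_{\tilde v}(t).
\]
Let $Q(v,\tilde v)$ be the integral in \eqref{INS} with $v\cdot\nabla\tilde v$ in place of $v\cdot\nabla v$. By \eqref{LpLq} with $q=4/3$,
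\begin{equation}\label{bil}
E_{Q(v,\tilde v)}(t)\ls\int_0^1(1-\rho)^{-\frac34}\rho^{-\frac34}E_v(\rho t)E_{\tilde v}(\rho t)\,d\rho .
\end{equation}
For the linear part $v^0(t):=e^{-t\bA_U}v_0$ we have $E_{v^0}\ls\|v_0\|_2$. Hence, after decreasing $\varepsilon$, the contraction principle in the norm $\sup_{t>0}E_v(t)$ gives a unique solution in a ball of radius $C\|v_0\|_2$. The iteration preserves continuity and the property $t^{1/2}\|\nabla v(t)\|_2\to0$ as $t\to0$. So the solution lies in the stated class.

Finally, $E_{v^0}(t)\to0$ as $t\to\infty$, by \eqref{LpLq} and the density of $L^2_\sigma\cap L^{4/3}$ in $L^2_\sigma$. By \eqref{bil} and Fatou's lemma, $M:=\limsup_{t\to\infty}E_v(t)$ satisfies $M\ls M^2$. Since $M\ls\varepsilon$, we conclude that $M=0$ if $\varepsilon$ is small. \qed

\end{document}
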